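# Geodesic freedom of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1983, M. Gromov asked whether the volume of a closed Riemannian manifold bounds the length of its shortest closed geodesic. The answer is positive for essential manifolds and for the 2-sphere. We show that it is negative for all spheres of sufficiently high dimension: they carry smooth metrics of arbitrarily small volume in which every closed geodesic has at least unit length. The volume is removed along small 2-tori whose shapes range over a modular curve, so that no short loop is in equilibrium. The tori are spread over the sphere by blowing down, a mapping torus argument, and surgery.

## 1. Introduction

Let $L(g)$ denote the least length of a nonconstant closed geodesic of a metric $g$ on a closed $n$-manifold. Gromov ([10], p. 135) asked whether
$$L(g)^n\le C\ \mathrm{vol}(g).\tag{1.1}$$
One may ask for a constant depending only on $n$, or allow it to depend on the manifold (see [8], §2). We show that even the weaker statement fails for the standard sphere.

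**1.1 Systoles and the volume.** Gromov [10] proved (1.1) for essential manifolds, by bounding the length of the shortest noncontractible loop. This extends Loewner's inequality for the 2-torus. I. Babenko [4] showed that no such systolic bound holds on inessential orientable manifolds. For the higher systoles, Babenko and M. Katz [5], following an example of Gromov's, showed that the expected inequalities fail on large classes of manifolds. They are then called *systolically free* (see also [11]).

These constructions control minimizing cycles only. On a sphere there is nothing to minimize, and (1.1) concerns all critical points of the length.

**1.2 Positive results.** C. Croke [7] proved (1.1) for $S^2$. He and A. Treibergs [18] proved it for convex hypersurfaces. In every dimension the volume bounds the length of the shortest stationary 1-cycle [14] and of the shortest geodesic loop [17]. R. Rotman [16] showed that the angle of the loop can be taken as close to $\pi$ as desired, with a constant depending on the angle.

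**1.3 Doubts.** Rotman remarked in [16] that (1.1) might fail in higher dimensions. Its analogue fails for Reeb flows on $S^3$ [1]. There are also 3-spheres of small volume with no sweepout by short curves [2], which obstructs the usual min-max argument without excluding short closed geodesics. The question is recorded as open for every $S^n$, $n\ge3$, in [8] and recently in [9].

**1.4 Statement of results.**

**Definition.** A closed $n$-manifold is *geodesically free* if $\inf_g \mathrm{vol}(g)/L(g)^n=0$, the infimum being over all smooth Riemannian metrics.

**Theorem 1.** *The standard sphere $S^n$ is geodesically free for every $n\ge4027$. More precisely, it admits smooth metrics $g_i$ of uniformly bounded diameter with $L(g_i)\ge1$ and $\mathrm{vol}(g_i)\to0$.*

**Theorem 2.** *For every compact connected manifold $X$, with or without boundary, the closed manifold $\partial(X\times D^{4028})$ admits such metrics.*

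We have not tried to minimize the dimension. The spheres of dimension $3\le n<4027$ are not settled here, and neither is the analogous question for the diameter.

**1.5 The construction.** The metrics of [5] are built from the flat tori $(du-x\,dw)^2+dw^2$, which form a horocycle in the space of flat tori of unit area. We use the whole hyperbolic plane. The logarithm of the length of a lattice vector is then a Busemann function, which has no critical points. However small the tori are, each short loop in them slides toward a cusp. This gives a closed 4-manifold $M$ whose volume can be removed without creating short closed geodesics (section 2).

The same is true of any manifold covered by open sets $M\times X$ in a commuting fashion (section 3). Such coverings resemble the F-structures of J. Cheeger and Gromov [6], with $M$ in place of a torus. There are two obstacles to covering a sphere.

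First, $M$ is not spin, so no product $M\times X$ is an open subset of a sphere. We therefore cover a complex blow-up, and show that the metrics can be blown down. A mapping torus argument borrowed from M. Mather [12] then produces a product of spheres $F$ which can take the place of $M$, and covers $S^1\times\mathbb R^{51}$ by copies of $F$ (section 4).

Second, the resulting structure along a circle uses 51 extra dimensions. For the $k$ coordinate circles of $S^{2k-1}$ we supply them from a large factor $S^m$. We then lower $m$ by surgeries, two dimensions at a time, until we reach $S^2$, which is removed by one more blow-down (section 5). These surgeries are modeled on the round handles of D. Asimov [3]. As in [5], Proposition 4.2, a sphere is first replaced by a homologous product.

## 2. Deflation and the modular torus bundle

By a *form* we mean a smooth nonnegative quadratic form $Q(p)$ on the cotangent bundle. An example is $p(v)^2$, where $v$ is a vector field. Given a metric $g$, with dual norm $|p|$, and a smooth function $\lambda(t)\ge0$, consider the Hamiltonian
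$$H=\tfrac12\big(|p|^2+\lambda(t)\,Q(p)\big).\tag{2.1}$$
A *closed orbit* is a solution $\gamma:[0,T]\to T^*M$ with $\gamma(0)=\gamma(T)$. Its *extent* is $\int_0^T|p|\,dt$.

**Definition 2.1.** A *deflation* of a closed manifold $M$ is a pair $(g,Q)$ such that:

(i) $Q$ is nonzero at almost every point of $M$;

(ii) there is a $\delta>0$ such that, for every $\lambda(t)\geq 0$, every closed orbit of extent less than $\delta$ has $p\equiv0$.

**Lemma 2.2.** *A manifold with a deflation admits metrics as in Theorem 1.*

*Proof.* For constant $\lambda$, let $g_\lambda\le g$ be the metric dual to $|p|^2+\lambda Q$. By (i) and dominated convergence, $\mathrm{vol}(g_\lambda)\to0$ as $\lambda\to\infty$. Along a unit speed $g_\lambda$-geodesic we have $0<|p|\le1$, so (ii) gives $L(g_\lambda)\ge\delta$. Now rescale. ∎

We will use three elementary rules. They apply equally when $\lambda Q$ is a sum of several terms of this kind.

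(a) If $Q(df)=0$, then $|\dot f|\le|df|\,|p|$ along an orbit. Thus the variation of $f$ is controlled by the extent.

(b) A term which vanishes along an orbit can be dropped from $H$, because it is nonnegative and so its differential vanishes there too. If all terms vanish along a closed orbit of extent less than $L(g)$, the orbit is a $g$-geodesic, and so $p\equiv0$.

(c) For a vector field $E$, we have
$$\frac d{dt}\,p(E)=\tfrac12(\mathcal L_Eg)(p^\sharp,p^\sharp)-\tfrac\lambda2(\mathcal L_EQ)(p).$$
Hence, if $\mathcal L_Eg\ge0$ and $\mathcal L_EQ\le0$ along a closed orbit, then $\lambda\,\mathcal L_EQ$ vanishes along it.

**Markings.** A *marking* of a manifold is a finite family of closed submanifolds $B_j$, each with a tubular neighborhood identified with a disk bundle in a Hermitian vector bundle. Near $B_j$ we thus have a radius $r_j$, multiplications by complex numbers of modulus at most 1, an Euler field $E_j$, and a rotation field $v_j$. We require that near each point there be coordinates in $\mathbb R^l\times\prod_j\mathbb C^{d_j}$ in which these are the standard objects of the $j$-th factor. Here the product is over the $B_j$ through the point. The tubular neighborhoods may be shrunk at will.

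A function is *marked* if, near each $B_j$, it is unchanged by the multiplications. A diffeomorphism is *marked* if, near each $B_j$, it preserves $r_j$ and commutes with the multiplications. A vector field is marked if its flow is. There are partitions of unity by marked functions, and a regular level set of a marked function inherits a marking.

The *blow-up* $\widehat Y$ of a marked manifold $Y$ replaces each $\mathbb C^{d_j}$ by the tautological line bundle over $\mathbb CP^{d_j-1}$. It is marked by submanifolds $\widehat B_j$ of codimension 2.

Suppose there is a single $B$, of codimension 2. By uniqueness of tubular neighborhoods, any diffeomorphism of pairs is then isotopic to a marked one, after conjugating the scalars over some components of $B$. Conjugation affects none of the conditions below.

Let $M$ be marked by a single, possibly empty, submanifold $Z$ of codimension 2. A deflation is *tame* if near $Z$
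$$\mathcal L_Eg\ge0\quad\text{and}\quad Q=c\,p(v)^2,\qquad c>0\ \text{constant}.\tag{2.2}$$

**Proposition 2.3.** *There is a marking of $W=S^4$ by a pair of points with the following property. Let $Z_0\subset\widehat W$ be the two exceptional spheres. Let $(M,Z)$ be obtained from $(\widehat W,Z_0)$ by attaching, at two points of each sphere, a tube $(S^3,S^1)\times[0,1]$, so that $M$ and $Z$ are orientable. Then $M$ has a tame deflation.*

*Proof.* **The manifold.** Let $SL_2(\mathbb Z)$ act on the upper half-plane $\{\tau=x+iy\}$, and linearly on the torus $T^2=\mathbb R^2/\mathbb Z^2$ with coordinates $(u,w)$. Remove the translates of the horoball $\{y>4\}$ from the half-plane, and call the result $\widetilde B$. In $\widetilde B\times T^2$, collapse the $u$-circles over $\{y=4\}$, and extend this equivariantly to the other boundary components. We obtain a smooth manifold $\widetilde M$ with an action of $SL_2(\mathbb Z)\ltimes T^2$. Near $y=4$ its coordinates are $x$, $w$ and $z=re^{2\pi iu}$, where $r=4-y$.

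Let $\Gamma$ be generated by
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}-1&1\\-4&3\end{pmatrix}.$$
These parabolic elements fix $\infty$ and $\frac12$, respectively, and pair the sides of the ideal quadrilateral $(\infty,0,\frac12,1)$. So $\Gamma$ is a free group acting freely on $\widetilde B$, with this quadrilateral as fundamental domain. Put $M=\widetilde M/\Gamma$, a closed orientable manifold. Let $Z\subset M$ consist of the two tori $\{z=0\}$ at the cusps $\infty$ and $\frac12$. The stabilizer of $\infty$ acts by $z\mapsto e^{2\pi iw}z$, so $Z$ is marked by the coordinate $z$.

The quadrilateral consists of two Farey triangles. The part of $\widetilde M$ over $(\infty,0,1)$ is a hexagon times $T^2$, with the circles $(1,0)$, $(0,1)$, $(1,1)$ collapsed over alternate sides. This is $\mathbb CP^2$ with balls removed around the three fixed points of the standard torus action (cf. [15]). The cusp $\infty$ corresponds to a projective line.

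The first generator identifies the two boundary spheres which meet this line, by a map $(z_1,z_2)\mapsto(z_1,\bar z_2)$. This attaches a tube as in the statement. Without the tube, the piece is $\mathbb CP^2$ minus a ball disjoint from the line, that is, a blown-up 4-ball. The second triangle gives the same picture. The two blown-up balls are glued by an orthogonal map, and together form $\widehat W$.

**The metric and the form.** The function
$$V=\frac{|p_w+\tau p_u|^2}{y}=y\,p_u^2+\frac{(p_w+xp_u)^2}{y}$$
is $SL_2(\mathbb Z)$-invariant. For fixed $(p_u,p_w)\ne0$ it has no critical points in $\tau$. Define invariant forms $V_0,V_1$, equal to $V$ outside the translates of $\{y>3\}$, by setting
$$V_i=\beta_i(y)\,p_u^2+\alpha_i(y)\,(p_w+xp_u)^2\qquad(2\le y<4).$$
Here $\alpha_i=1/y$ and $\beta_i=y$ for $y\le3$, and:

- $\alpha_0>0$, $\alpha_0'\le0$ and $\beta_0'>0$. Near $y=4$, $\alpha_0$ is constant and $\beta_0=(2\pi r)^{-2}$.
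- $\alpha_1'<0$ for $y<7/2$, and $\alpha_1=0$ for $y\ge7/2$.
- $\beta_1'\ge0$, with strict inequality for $y\le7/2$, and $\beta_1$ is constant near $y=4$.

Give $\widetilde B$ an invariant metric equal to $dx^2+dy^2$ for $y\ge2$. Let $g$ be dual to $|p_{\widetilde B}|^2+V_0$, and let $Q=V_1$. Near $z=0$ the dual of $g$ is $p_x^2+\alpha_0\,p(\partial_w+x\partial_u)^2$ plus the Euclidean form in $z$. Hence $g$ and $Q$ are smooth on $M$ and satisfy (2.2).

**Closed orbits.** Consider a closed orbit of extent less than $\delta$, with $\delta$ small. Its projection to $\widetilde B/\Gamma$ is shorter than $\delta$, so it lifts to a closed orbit over a loop $b(t)$ in $\widetilde B$. Along the lift, $(p_u,p_w)$ is constant. By rule (b), it suffices to show that $\lambda Q$ vanishes along the orbit. We may therefore assume $(p_u,p_w)\ne0$.

*Case 1: $b$ is not contained in a translate of $\{y>2\}$.* Then it stays where $V_0=V_1=V$, and
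$$\nabla_t\dot b=-\tfrac12(1+\lambda)\nabla V.$$
Let $h$ be the squared distance to a point at a small fixed distance from $b(0)$ in the direction of $\nabla V$. Then $h$ is convex and $\langle\nabla h,\nabla V\rangle<0$ on the $\delta$-ball about $b(0)$. The choice of $\delta$ is uniform, because $b(0)$ and the direction of $(p_u,p_w)$ range over a compact set modulo $\Gamma$. Thus $\ddot h>0$ along a closed orbit, which is impossible.

Otherwise we translate $b$ into $\{y>2\}$. Where $y<4$, the equations are
$$\ddot x=-(\alpha_0+\lambda\alpha_1)\,p_u(p_w+xp_u),$$
$$\ddot y=-\tfrac12(\beta_0'+\lambda\beta_1')\,p_u^2-\tfrac12(\alpha_0'+\lambda\alpha_1')(p_w+xp_u)^2 .$$

*Case 2: $p_u\ne0$.* The orbit avoids $y=4$, where $\partial_u=0$. Since $\int\ddot x\,dt=0$, the function $\bar x=x+p_w/p_u$ vanishes somewhere, and so $|\bar x|<\delta$ throughout. For small $\delta$ we have $\beta_0'+\alpha_0'\bar x^2>0$ and $\beta_1'+\alpha_1'\bar x^2\ge0$. Then $\ddot y<0$, which is impossible.

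*Case 3: $p_u=0$.* Here $Q=\alpha_1p_w^2$. If the orbit meets $\{\alpha_1>0\}$, it avoids $y=4$, and $\ddot y\ge-\frac12\lambda\alpha_1'p_w^2\ge0$. Hence $\lambda\alpha_1'$ vanishes along it, and so does $\lambda Q$. ∎

## 3. Commuting products and blowing down

In this section $(M,Z)$ is any manifold with a tame deflation $(g_M,Q_M)$. The case $Z=\emptyset$ is allowed.

Let $Y$ be a manifold marked by submanifolds $B_j$ of codimension 2. A *chart* is a marked function $\varphi\ge0$ together with a diffeomorphism of $U=\{\varphi>0\}$ onto a product $M\times X$. Its *slides* are the maps $(m',x)\mapsto(m,x)$ of $U$, one for each $m\in M$.

**Definition 3.1.** An *$M$-atlas* is a finite family of charts $(\varphi_\alpha,U_\alpha)$ satisfying the following conditions.

(i) The slides of each chart preserve all the functions $\varphi_\beta$. The slides of different charts commute.

(ii) If $Z\ne\emptyset$, each chart *owns* one $B_j$, and different charts own different ones. This means that $B_j\cap U_\alpha=Z\times X_\alpha$, and that near $B_j$ the radius and the multiplications are those of the factor $M$.

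(iii) Near each $B_j$ which a chart does not own, its slides preserve $r_j$ and commute with the multiplications.

The atlas is *full* if the $U_\alpha$ cover $Y$. A set is *saturated* if the slides preserve it. A function is *invariant* if it is marked and the slides preserve it.

An atlas restricts to saturated open sets and to regular level sets of invariant functions. It pulls back to products with other manifolds. Any $\varphi_\alpha$ may be multiplied by a nonnegative invariant function.

A map which commutes with the slides of $M\times X$ is the product of the identity of $M$ and a map of $X$. It follows that each intersection $\bigcap_{\alpha\in I}U_\alpha$ is a product $M^I\times X_I$, with the slides acting on the respective factors. The factor $X_I$ is the set of points whose $M$-coordinates all equal a base point chosen away from $Z$. It is marked by the $B_j$ not owned by these charts.

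**Lemma 3.2.** *Let $Y$ be closed, with a full atlas. Choose $s>0$ so that the sets $\{\varphi_\alpha>3s\}$ cover $Y$. Then $Y$ has a metric $\hat g$ such that $\mathcal L_{E_j}\hat g\ge0$ near each $B_j$, and such that on each set $\{\varphi_\alpha>2s\}$ it is the product of $g_M$ with a metric on the second factor.*

*Proof.* Given $y\in Y$, let $I=\{\alpha:\varphi_\alpha(y)>s\}$. Choose a neighborhood $M^I\times O$ of $y$ on which $\varphi_\beta<2s$ for $\beta\notin I$, where $O\subset X_I$ has marked coordinates. Give it the product of the metrics $g_M$ and the Euclidean metric of $O$. Pull back to it a marked bump function on $O$.

Finitely many of these functions have positive sum. Normalize them and use them to average the metrics. On $\{\varphi_\alpha>2s\}$ only terms with $\alpha\in I$ contribute, and their weights do not depend on the $\alpha$-th factor $M$. This gives the product property. Near $B_j$ the weights are constant along $E_j$, and each local metric satisfies the required inequality. ∎

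**Proposition 3.3.** *Let $N$ be a closed marked manifold, the marking being possibly empty. If $\widehat N$ has a full $M$-atlas, then $N$ has a deflation.*

*Proof.* Take $s$ and $\hat g$ on $\widehat N$ from Lemma 3.2. Averaging Euclidean metrics in the same way gives a metric $g_N$ on $N$ with $\mathcal L_{E_j}g_N\ge0$ near $B_j$. Scale it so that its pullback to $\widehat N$ is at most $\hat g$. Choose $\varepsilon$ so that everything asserted near $B_j$, including (2.2), holds for $r_j<7\varepsilon$.

Let $\theta=\prod_j\chi_0(r_j)$ and $\Theta=\prod_j\chi(r_j)$, for nondecreasing cutoff functions as follows. The function $\chi_0$ is 0 near 0 and 1 for $r\ge\varepsilon$. The function $\chi$ is 0 for $r\le2\varepsilon$ and 1 for $r\ge3\varepsilon$. Then
$$g=\theta\hat g+(1-\theta)g_N$$
is a smooth metric on $N$. For $r_j<7\varepsilon$ we have $\mathcal L_{E_j}g\ge0$, since the extra term $E_j(\theta)(\hat g-g_N)$ is nonnegative.

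Let $\phi_\alpha\in[0,1]$ be a smooth function of $\varphi_\alpha$ which is positive exactly where $\varphi_\alpha>3s$. Let $Q_\alpha$ be the form $Q_M$ in the chart $\alpha$. Let $\psi(r)$ be a smooth function of $r^2$ with $\psi'<0$ on $(0,6\varepsilon)$ and $\psi=0$ for $r\ge6\varepsilon$. Multiplying $\psi$ by a large constant, we may assume that
$$-r\psi'(r)\ \ge\ 2c\,\sup\sum_jE_j(\Theta)\qquad(\varepsilon\le r\le4\varepsilon),\tag{3.1}$$
with $c$ as in (2.2). Put
$$Q=\sum_\alpha\phi_\alpha\,\Theta\,Q_\alpha+\sum_j\psi(r_j)\,p(v_j)^2 .$$
This is a smooth form on $N$. The first sum is nonzero almost everywhere on $\{\Theta>0\}$, and the second is nonzero almost everywhere on the complement.

The form $Q$ annihilates each $d\varphi_\alpha$ off the $B_j$, and annihilates $dr_j$ for $0<r_j<7\varepsilon$. For the chart owning $B_j$, the latter follows from (2.2). Consider a closed orbit of sufficiently small extent. By rule (a), each $r_j$ varies by less than $\varepsilon$ along it, within the range $r_j<7\varepsilon$. If the orbit meets $\{\Theta>0\}$, each $\varphi_\alpha$ varies by less than $s$.

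Call a chart *active* if its term $\lambda\phi_\alpha\Theta Q_\alpha$ does not vanish identically along the orbit. If $\alpha$ is active, the orbit lies where $\varphi_\alpha>2s$ and all $r_j>\varepsilon$. There $g=\hat g$ is a product on $M\times X_\alpha$.

**Step 1.** *An active chart owns some $B_j$, and $\varepsilon<r_j<4\varepsilon$ along the orbit.*

Suppose not. Then either $Z=\emptyset$, or $r_j>3\varepsilon$ along the orbit for the owned $B_j$. Near the orbit, $\Theta$ is therefore a function on $X_\alpha$. By Definition 3.1, all terms of $Q$ are functions on $T^*X_\alpha$, except the term of $\alpha$ and the term of the owned $B_j$. So the $M$-component is a closed orbit of
$$\tfrac12\big(|p_M|^2+\lambda_1(t)\,Q_M+\lambda(t)\,\psi(r)\,p(v)^2\big),$$
where $\lambda_1$ is $\lambda\phi_\alpha\Theta$ evaluated along the orbit.

If this component meets $\{r\le6\varepsilon\}$, it stays in $\{r<7\varepsilon\}$. Rule (c), applied to the Euler field, then shows that $\lambda\,r\psi'(r)\,p(v)^2$ vanishes along it. Since $v=0$ where $r=0$, the last term of the Hamiltonian vanishes along the orbit in any case, and we drop it. As $(g_M,Q_M)$ is a deflation, we get $p_M\equiv0$. This contradicts activity.

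**Step 2.** Drop the terms of the inactive charts. Let $S$ be the set of $j$ such that the orbit meets $\{r_j\le6\varepsilon\}$, and drop the terms of the other $j$. The field $E=\sum_{j\in S}E_j$ is defined near the orbit, and $\mathcal L_Eg\ge0$.

By Step 1, the term of an active chart equals $c\,\phi_\alpha\Theta\,p(v_j)^2$ near the orbit, where $j\in S$ is the index it owns. The field $E$ preserves $\phi_\alpha$ and $v_j$. By (3.1), the derivative along $E$ of the sum of the remaining terms is at most
$$\tfrac12\sum_{j\in S}r_j\psi'(r_j)\,p(v_j)^2\le0 .$$
By rule (c), $\lambda\psi(r_j)p(v_j)^2$ vanishes along the orbit for every $j\in S$. So no chart is active, all terms vanish, and rule (b) gives $p\equiv0$. ∎

## 4. Engulfing, mapping tori, and products of spheres

Fix a smooth convex function $\kappa\ge0$ on $[0,\infty)$ whose zero set is $[0,1]$.

**Definition.** A closed marked manifold $Y$ is *engulfed in $Y\times\mathbb R^k$* if $Y\times\mathbb R^k$ has an atlas and an invariant function $\sigma$ such that:

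- 0 is a regular value of $\sigma$;
- the set $J=\{\sigma\ge0\}$ is compact and is covered by the charts;
- $\sigma>0$ on $Y\times0$.

**Lemma 4.1.** *With $(M,Z)$ and $W$ as in Proposition 2.3, the manifold $\widehat W\times\widehat W$ is engulfed in $\widehat W\times\widehat W\times\mathbb R^2$ by an $M$-atlas.*

*Proof.* Choose two disjoint coordinate patches $\mathbb R\times\mathbb R\times\mathbb C$ in $\widehat W$, centered on the two exceptional spheres. Write the coordinates as $(b,b',z)$, where $z$ gives the marking near $z=0$. Use the norm $\max(|b|,|b'|,|z|)$.

In each patch times $\mathbb R$, add to the half-space $\{t\le0\}$ a solid tube along an arc in the $(b,t)$-plane. We may take the tube to be independent of $z$ near $z=0$. This realizes $(M,Z)$ as the regular zero set of a marked function $f(w,t)$ on $\widehat W\times\mathbb R$, with $f=t$ outside the two unit boxes.

For small $\mu\in(0,1)$, the flow of $\nabla f/|\nabla f|^2$ identifies $\{|f|<\mu\}$ with $M\times(-\mu,\mu)$ compatibly with the marking. (The gradient is Euclidean in the patches and equals $\partial_t$ outside them.) Let $\varphi$ be a function of $f$ which is positive exactly on this set and equals 1 for $|f|\le\eta$, where $0<\eta<\mu$. This is a chart.

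Let $\varphi_\eta$ be the chart obtained by shrinking this picture by the factor $\eta$ in both patches and in $t$. Then $\varphi_\eta(w,0)=1$ unless $w$ lies in a patch and $\|w\|\le\eta$. The charts $\varphi_\eta(w_1,t_1)$ and $\varphi(w_2,t_2)$ form an atlas on $(\widehat W\times\mathbb R)^2$.

Let $K=\sup|f-t|$. Let $\omega(w_1)\in[0,1]$ be a marked function, compactly supported in the patches, with $\omega=1$ for $\|w_1\|\le K+1$. Define a marked diffeomorphism $\Phi$ of $(\widehat W\times\mathbb R)^2$ in two steps. First add $\omega(w_1)\,b(w_1)$ to $t_2$. Then apply the time-one flow of the field
$$\omega(w_1)\,\big(f(w_2,t_2)-t_2\big)\,\partial/\partial b$$
acting on $w_1$.

Write $\Phi(w_1,0;w_2,0)=(w_1',0;w_2,t_2)$, and suppose that $w_1'$ lies in a patch with $\|w_1'\|\le\eta$. The flow moves $b$ by at most $K$, so $\omega=1$ along the entire flow line. Hence $t_2=b(w_1)$, and
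$$b(w_1')=b(w_1)+f(w_2,t_2)-t_2=f(w_2,t_2).$$
Thus $|f(w_2,t_2)|\le\eta$. We conclude that at every point of $\Phi(\widehat W^2\times0)$, one of the two chart functions equals 1.

For large $R$ and generic $c_0\in(0,1)$, put
$$\sigma=\varphi_\eta(w_1,t_1)+\varphi(w_2,t_2)-\kappa(|t_1|/R)-\kappa(|t_2|/R)-c_0 .$$
This function is invariant, because $\kappa(|t_i|/R)$ vanishes on the $i$-th chart. It has 0 as a regular value and is positive on $\Phi(\widehat W^2\times0)$. The set $\{\sigma\ge0\}$ is compact and covered. Pull everything back by $\Phi$. ∎

An *open stratum* of a marked manifold is a component of the set of points lying in exactly a given collection of the $B_j$.

We will use the relative s-cobordism theorem (see [13]) in the following form. A compact smooth h-cobordism of dimension at least 6 with fundamental group $\mathbb Z$ is a product, and a given product structure on its lateral boundary can be extended. There is no torsion obstruction, since $\mathrm{Wh}(\mathbb Z)=0$.

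**Lemma 4.2.** *Suppose that $Y$ is engulfed in $Y\times\mathbb R^k$, $k\ge1$, and that its open strata are simply connected. Then $S^1\times Y\times Y\times\mathbb R^{2k+3}$ has a full atlas for which $\kappa(|y|)$, $y\in\mathbb R^{2k+3}$, is invariant.*

*Proof.* **A mapping torus.** Put $P=Y\times\mathbb R^k$. Let $h:P\to P$ multiply the second factor by a positive constant so small that $\sigma>0$ on $h(J)$. Let $\vartheta(t)$ equal 0 for $t\le0$ and 1 for $t\ge\frac14$, with $\vartheta'>0$ in between. Define
$$\sigma_t=(1-\vartheta(t))\,\sigma+\vartheta(t)\,\sigma\circ h\quad(0\le t\le1),\qquad\sigma_{t+1}=\sigma_t\circ h .$$
The compact sets $\{\sigma_t\ge0\}$ increase with $t$, contain $Y\times0$ in their interior, and exhaust $P$. Zero is a regular value of $(q,t)\mapsto\sigma_t(q)$. Indeed, at a zero with $0<t<\frac14$ we have $\sigma<0<\sigma\circ h$, so the $t$-derivative is positive.

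Let $\mathcal T$ be the quotient of $P\times P\times\mathbb R$ by $(q,q',t)\mapsto(h^{-1}q,h^{-1}q',t+1)$. It is a marked copy of $S^1\times P\times P$. The functions
$$u=\sigma_t(q),\qquad u'=\sigma_{t+1/2}(q')$$
descend to $\mathcal T$. Put $A=\{u\ge0,\ u'\ge0\}$.

For $\frac14<t<1$ we have $u=\sigma(hq)$. On this slab, use the atlas of $P$ pulled back by $h$, acting on $q$. For $-\frac14<t<\frac12$ we have $u'=\sigma(hq')$, and we use the same atlas acting on $q'$. Multiply the chart functions by bump functions of $t$ which are positive exactly on the respective slabs.

The two families commute, and the two slabs cover the circle. We obtain an atlas on $\mathcal T$ which covers $A$, and for which $u$ and $u'$ are invariant. The differentials $du$ and $du'$ are independent where $u=u'=0$, since near any point one of these functions does not depend on $t$. So $A$ is a compact manifold with corners.

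The infinite cyclic cover of $A$ is a subset of $P\times P\times\mathbb R$ whose slices increase with $t$ and exhaust $P\times P$. Pushing compact sets in the $t$-direction shows that its inclusion is a homotopy equivalence on each open stratum. Hence so is the inclusion in $A$ of the core
$$C_0=S^1\times Y\times Y\times0 .$$

For small $c_1>0$, the set $A_1=\{uu'\ge c_1\}\subset A$ has smooth boundary and contains the core in its interior. It is a deformation retract of $A$ in each stratum, as one sees from a marked vector field pointing into $A$. Put
$$A'=\{(q,w)\in A\times\mathbb R^3:\ uu'-|w|^2\ge c_1\}.$$
This is $A_1\times D^3$ with rounded corners. It is covered by the pulled-back atlas, and the function $uu'-|w|^2$ defining its boundary is invariant.

**Identification of $A'$.** Remove from $A'$ a small open tubular neighborhood $C_0\times\mathring D^{2k+3}$ of the core, and call the remaining cobordism $C$. Consider one open stratum. The core has codimension at least 3, and the inclusion of $\partial(A_1\times D^3)$ in $A_1\times D^3$ is 2-connected. So the stratum of $C$ and its two ends all have fundamental group $\mathbb Z$. By excision in the universal cover, the inclusion of the inner end is a homotopy equivalence.

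We now construct a marked vector field on $C$ whose flow lines run from the inner end to the outer end. We proceed stratum by stratum, starting with the deepest. Suppose the field has been constructed near the deeper strata. Remove small tubular neighborhoods of these from the closure of the given stratum. What remains is a compact cobordism of dimension at least 6, and the field gives a product structure on its lateral boundary. By Poincaré duality it is an h-cobordism. The s-cobordism theorem extends the field over it, and a marked partition of unity extends the field to a neighborhood.

Thus $A'$ is a marked copy of $C_0\times D^{2k+3}$. After reparametrizing the flow lines, the radius of the disk is a function of $uu'-|w|^2$ on a collar of the boundary. Identify the open disk radially with $\mathbb R^{2k+3}$, so that $\{|y|\ge1\}$ lies in this collar. Then $\kappa(|y|)$ is invariant. ∎

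**Proposition 4.3.** *The 23-manifold $F=S^1\times(S^4)^4\times S^6$ has a deflation. Moreover, $S^1\times\mathbb R^{51}$ has a full $F$-atlas for which $\kappa(|y|)$ is invariant.*

*Proof.* The open strata of $\widehat W$ are two 2-spheres and $S^3\times\mathbb R$. So Lemmas 4.1 and 4.2 give a full $M$-atlas on $S^1\times\widehat W^4\times\mathbb R^7$. It restricts to the level set $\{\kappa(|y|)=1\}=S^1\times\widehat W^4\times S^6$, which is a blow-up of $F$. By Proposition 3.3, $F$ has a deflation.

From now on we regard $F$ as unmarked. Being a product of spheres, it embeds as a hypersurface in $\mathbb R^{24}$, and we let it pass through the origin. A tubular neighborhood of $F$, with a bump function $\varphi$ of the normal coordinate equal to 1 on $F$, is a chart. Taking $\sigma=\varphi-c_0$ for a generic $c_0\in(0,1)$, we see that a point is engulfed in $\mathbb R^{24}$. Apply Lemma 4.2 with $Y$ a point and $k=24$. ∎

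## 5. Surgery and the sphere

In this section all atlases are $F$-atlases, and $a=51$.

**Lemma 5.1.** *Let $\Sigma_k=\{\zeta\in\mathbb C^k:\sum_j\kappa(|\zeta_j|)=1\}$, a smooth $(2k-1)$-sphere. Then $\Sigma_k\times(\mathbb R^a)^k$ has a full atlas for which the convex proper function $\rho(y)=\sum_j\kappa(|y_j|)$ is invariant.*

*Proof.* Let a copy of the atlas of Proposition 4.3 act on $(\arg\zeta_j,y_j)$, and multiply its functions by $\kappa(|\zeta_j|)$. The $k$ copies act on different variables and preserve all the $|\zeta_j|$. At each point some $\kappa(|\zeta_j|)$ is positive. ∎

We will change atlases locally in the following way.

**Exchange.** Suppose $N$ has a full atlas, and a saturated open set $\Omega$ carries a second atlas such that the two together form an atlas on $\Omega$. Let $\omega:\Omega\to[0,1]$ be compactly supported and invariant for both, with $\{\omega>0\}$ covered by the second. Multiply the old chart functions by $1-\omega$ and the new ones by $\omega$. The result is a full atlas on $N$, which agrees with the second atlas on the interior of $\{\omega=1\}$.

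Put $n=4027$. For a compact $(n-1)$-manifold $X$ with a Hermitian line bundle $\Lambda$, let $N(X,\Lambda)$ be the boundary of the disk bundle of $\Lambda$, with corners rounded. It is a closed $n$-manifold, marked by $\partial X$, whose normal bundle is $\Lambda|_{\partial X}$.

**Definition 5.2.** The pair $(X,\Lambda)$ has *type $m$* if the following conditions hold.

(i) $X$ and $\partial X$ are simply connected. There is an embedded $m$-sphere $S\subset\partial X$ whose inclusion in $X$ is a homotopy equivalence.

(ii) $N(X,\Lambda)$ has a full atlas.

(iii) There is a saturated open set $V\times\mathring D^{24}\times\mathring D^2$ in $N(X,\Lambda)$ on which the atlas is pulled back from $V$. It meets $\partial X$ in $V\times\mathring D^{24}\times0$, and the coordinate $z\in\mathring D^2$ gives the marking near $z=0$.

(iv) $S$ lies in $V=V\times0\times0$, and has trivial normal bundle in $V$. Some compactly supported invariant function $V\to[0,1]$ equals 1 near $S$.

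**Lemma 5.3.** *There is a pair of type $3876$.*

*Proof.* Take $k=76$, so that $ka=3876$ and $ka+2k-1=n$. The level set $\{\rho(y)+s^2=1\}$ in $\Sigma_k\times\mathbb R^{ka}\times\mathbb R$ is $\Sigma_k\times S^{3876}$, and it has a full atlas by Lemma 5.1. Mark it by $z=\zeta_k$; the atlas does not involve $z$ for $|z|<1$. This manifold is $N(X,\Lambda)$ for $X=S^{3876}\times D^{150}$ and trivial $\Lambda$.

Where $|\zeta_2|,\dots,|\zeta_k|<1$, only the first copy of the atlas is present, and it is pulled back from $S^{3876}\times S^1$. The coordinates $\zeta_2,\dots,\zeta_{k-1}$ give 148 real dimensions. We can therefore take $V=S^{3876}\times S^1\times\mathring D^{124}$. ∎

**Lemma 5.4.** *Suppose there is a pair of type $m$, where $m$ is even and $4\le m\le3876$.*

*(A) If $m\ge6$, there is a pair of type $m-2$.*

*(B) If $m=4$, then $N(S^2\times D^{n-3},\Lambda)$ has a full atlas, where $\Lambda$ has degree $\pm1$.*

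*Proof.* **Step 1: leaving a single chart near $S$.** The codimension of $S$ in $V$ is $c=n-26-m\ge125$. Embed $F$ as a hypersurface through the origin of $\mathring D^{24}$. Its tubular neighborhood gives a chart on $V\times\mathring D^{24}\times\mathring D^2$, whose function we take equal to 1 near $F$. This chart commutes with the old atlas.

Perform an exchange, taking for $\omega$ the product of the function in (iv), a bump function of the normal coordinate of $F$, and a bump function of $|z|$ equal to 1 near 0. Near $S\times F$ only the new chart remains, and its function equals 1. By (iv) we obtain a saturated open set
$$\Omega=F\times S\times\mathbb R^{c+1}\times\mathbb C=V_1\times\mathbb R^{24}\times\mathbb C,\qquad V_1=F\times S\times\mathbb R^{b},$$
where $b=c-23\ge102=2a$. Here a small $z$-disk has been identified radially with $\mathbb C$, linearly near 0. Denote the coordinate in $\mathbb R^{24}$ by $x$.

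**Step 2: a product homologous to $S$.** In $S\times\mathbb R\subset S\times\mathbb R^b$, take the connected sum of $S\times0$ with a small hypersurface $\partial(S^3\times D^{m-2})$ lying above it. This is a hypersurface
$$T\cong S^3\times S^{m-3}$$
which maps to $S$ with degree $\pm1$. A meridian $\mathrm{pt}\times S^{m-3}$ bounds a disk $\Delta=\mathrm{pt}\times D^{m-2}$ which meets $T$ only in its boundary.

Frame $T$ in $S\times\mathbb R^b$ by its normal in $S\times\mathbb R$ and the remaining coordinate directions. Write the normal coordinates as $(y,y')\in\mathbb R^{2a}\times\mathbb R^{b-2a}$.

Let the atlas of Lemma 5.1, with $k=2$, act on the variables in $S^3\times\mathbb R^{2a}$. It commutes with the chart of Step 1. The function
$$\varrho_0=\rho(y)+|y'|^2+\kappa(|x|)+\kappa(|z|)$$
is proper on $F\times T\times\mathbb R^b\times\mathbb R^{24}\times\mathbb C$, and is invariant for both. Perform an exchange with $\omega$ a function of $\varrho_0$ which equals 1 for $\varrho_0\le3$.

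On $\{\varrho_0<3\}$ the slides now move only the variables in $S^3\times\mathbb R^{2a}$. Choose coordinates $y''\in\mathbb R^{23}$ on a patch of $F$, and put $\varrho=\varrho_0+|y''|^2$. The set $\{\varrho<2\}$ is a saturated tubular neighborhood of $T$ in $N(X,\Lambda)$, on which $\varrho$ is invariant.

**Step 3: the surgery.** Remove $\{\varrho\le1\}$. In its place put the hypersurface
$$\{\varrho=1+\kappa(|\xi|)<2\},$$
with coordinates in $S^3$, $\xi\in\mathbb R^{m-2}$, and $(y,y',y'',x,z)$. Glue its part $\{|\xi|>1\}$ to $\{1<\varrho<2\}$ by the map $\xi\mapsto\xi/|\xi|\in S^{m-3}$. If $m=4$, regard $\xi$ as a complex number, and also replace $z$ by $z\xi/|\xi|$ in the gluing map.

The atlas on $S^3\times\mathbb R^{2a}$ preserves $\varrho$, so it acts on the new piece, and the gluing map respects it. Hence the new manifold has a full atlas.

The sets $\{\varrho\le\text{const}\}$ meet each normal space of $T$ in convex bodies. So we have performed the surgery which corresponds to attaching $S^3\times D^{m-2}\times D^{n-2-m}$ to $X$ along the framed submanifold $T\subset\partial X$. The new manifold is $N(X',\Lambda')$, where $X'$ is the result of this attachment. The bundle $\Lambda'$ extends $\Lambda$, with $z$ as fiber coordinate over the handle.

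**Step 4: the new pair.** Let $V'$ be the result of the surgery on $V_1=\{x=z=0\}$. The disk $\Delta$ and a disk parallel to $\mathrm{pt}\times D^{m-2}$ in the new piece form a sphere $S'\subset V'$ of dimension $m-2$. Its normal bundle in $V'$ is trivial. Indeed, on both disks it is framed by the tangent space of $S^3$ and the unused coordinate directions, and the two framings agree on the common boundary.

The manifolds $X'$ and $\partial X'$ are simply connected, since $m-2\ge2$ and $T$ has large codimension. The homology of $(X',X)$ is $\mathbb Z$ in degrees $m-2$ and $m+1$, and zero otherwise. The first generator is represented by $S'$. The boundary of the second is $[T]=\pm[S]$. Therefore $S'\to X'$ is a homology equivalence, and hence a homotopy equivalence.

Suppose $m\ge6$. For $|x|<1$ and $|z|<1$, nothing in Steps 2 and 3 depends on $x$ or $z$. So this part of the modified $\Omega$ is a saturated set $V'\times\mathring D^{24}\times\mathring D^2$, with atlas pulled back from $V'$. For (iv), take a compactly supported function of the $\mathbb R^b$-coordinate of $V_1$ which equals 1 on a ball containing the projections of $\Delta$ and of all the modifications. Extend it by 1 over the new piece. This proves (A).

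Suppose $m=4$. Push $S'$ into the interior of $X'$. Its normal bundle is trivial, and the complement of its tubular neighborhood is a simply connected h-cobordism. Hence $X'\cong S^2\times D^{n-3}$. The clutching function of $\Lambda'$ along the equator of $S'$ is $\xi/|\xi|$, so $\Lambda'$ has degree $\pm1$. This proves (B). ∎

**Proof of Theorem 1 for $n=4027$.** Lemmas 5.3 and 5.4 give a full $F$-atlas on $N(S^2\times D^{n-3},\Lambda)$, with $\Lambda$ of degree $\pm1$. Up to conjugation of the scalars, this marked manifold is
$$\{(\ell,z,x):\ \ell\in\mathbb CP^1,\ z\in\ell\subset\mathbb C^2,\ x\in\mathbb R^{n-3},\ |z|^2+|x|^2=1\},$$
marked by $\{z=0\}$. This is the blow-up of the standard sphere $S^n\subset\mathbb C^2\times\mathbb R^{n-3}$ along $S^{n-4}$. By Proposition 3.3, $S^n$ has a deflation, and Lemma 2.2 applies. ∎

**Proof of Theorem 2.** Let $g$ be one of the metrics on $S^{4027}$ just constructed, with $L(g)\ge1$. Choose a smooth family of metrics $h_t$, $t>0$, on the sphere such that:

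- $h_t$ is $t^2$ times the unit round metric for small $t$;
- $\partial_th_t$ is positive definite for $t<1$;
- $h_t=g$ for $t\ge1$.

Then $dt^2+h_t$ is a smooth metric on the ball $\{t\le2\}$. The function $t^2$ is convex on it, and strictly convex on $\{t<1\}$.

Fix a metric $g_X$ on $X$ with no closed geodesic shorter than 1, which is a product on a collar $\partial X\times[0,2]$. Both conditions can be arranged by scaling. On $X\times S^{4027}$, use the metric $g_X+h_t$ over the collar, where $t$ is the distance to $\partial X$, and $g_X+g$ elsewhere. Collapsing the spheres over $\partial X$ gives a smooth metric on $\partial(X\times D^{4028})$. Its volume is at most $\mathrm{vol}(g_X)\,\mathrm{vol}(g)$, and its diameter is at most $\mathrm{diam}(g_X)+\mathrm{diam}(g)$.

Consider a closed geodesic of length less than 1. If it avoids $\{t<1\}$, it is a geodesic of the product $g_X+g$, and is therefore constant. Otherwise it lies in the Riemannian product of $\partial X$ with the ball. Its component in the ball is constant by convexity, and its component in $\partial X$ is constant by the choice of $g_X$. Thus $L\ge1$, and we let $\mathrm{vol}(g)$ tend to 0. ∎

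Taking $X=D^j$ in Theorem 2 gives the sphere $S^{4027+j}$, and completes the proof of Theorem 1.

**Remark 5.5.** Products of spheres require fewer dimensions. The atlas of Proposition 4.3 restricts to the level set $\{\kappa(|y|)=1\}$, so $S^1\times S^{50}$ is geodesically free by Proposition 3.3. Lemma 5.1 gives $S^3\times S^{101}$ in the same way.
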